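# Spectral gaps and local energy decay without the pressure condition in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a resonance-free strip and the resolvent bound $C\log\lambda/\lambda$ for hyperbolic trapped sets of Cantor type, in every dimension and with no restriction on their size. We assume either that the largest expansion rate is less than twice the smallest, or that one direction expands faster than all others. The theorem applies to convex obstacles and to manifolds with Euclidean or asymptotically hyperbolic ends. The main tool is a fractal uncertainty principle for non-conformal Cantor sets, whose proof does not use the Beurling–Malliavin theorem.

## 1. Introduction

Trapped rays force a loss of regularity in local energy estimates for the wave equation. Booth, Christianson, Metcalfe and Perry [BCMP] showed that degenerate trapping can cost a sharp power of a derivative. They contrast this with "sufficiently hyperbolic" trapping, which costs only a logarithm. Is hyperbolicity alone enough, or can a thick hyperbolic trapped set also cost a power? Zworski conjectured that hyperbolic trapping always gives a resonance-free strip [Zw2, Conjecture 3].

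### Previous results

- Ikawa [Ik] and Nonnenmacher–Zworski [NZ] obtain a strip under the *pressure condition* $\mathcal P(-\frac12\log J^u)<0$, where $J^u$ is the unstable Jacobian. This condition says that the trapped set is thin. Dolgopyat's method improves the pressure bound by a small amount [PS, BLT].
- In dimension two the condition was removed by Bourgain–Dyatlov [BD] for hyperbolic surfaces, using the approach of Dyatlov–Zahl [DZa]. It was then removed by Vacossin [Va1, Va2] for convex obstacles and by Tao [Ta] for variable curvature.
- In higher dimensions, Cohen [Co] proved a fractal uncertainty principle for sets that are porous on lines. Gaps without the pressure condition are known for classes of real and complex hyperbolic quotients, such as those in [JZZ1, Cu], and for baker's maps, as in [JZZ2].

To my knowledge, no result in dimension three or higher covers thick trapped sets for obstacles or for metrics that are not locally symmetric.

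### New results

Let $\Omega$ be connected, of dimension $d+1\ge2$, and of one of the following types.

- **(O)** $\Omega$ is the exterior in $\mathbb R^{d+1}$ of finitely many disjoint smooth convex bodies with positive principal curvatures. No body meets the convex hull of two others (Ikawa's condition). Here $P=-\Delta$ with Dirichlet conditions.
- **(E)** $\Omega$ is complete and, outside a compact set, consists of finitely many Euclidean ends. Here $P=-\Delta_g$.
- **(H)** $\Omega$ is an even asymptotically hyperbolic manifold. Here $P=-\Delta_g-d^2/4$.

Let $R(\lambda)=(P-\lambda^2)^{-1}$ be continued meromorphically from the upper half-plane. Let $\Phi^t$ be the geodesic or billiard flow and $\mathcal K$ its trapped set.

We assume that $\mathcal K$ is hyperbolic, with unstable bundle $E^u$. We also assume that it is of *Cantor type*, meaning that its local cross-sections are totally disconnected. Both assumptions hold automatically in case (O).

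Write $\mathfrak m(A)=\|A^{-1}\|^{-1}$. We consider two conditions, each required uniformly on $\mathcal K$ for $t\ge0$.

- **(B) Bunching:** $\|d\Phi^t|_{E^u}\|\le Ce^{-ct}\,\mathfrak m(d\Phi^t|_{E^u})^2$.
- **(D) Domination:** there is a continuous invariant splitting $E^u=E^1\oplus E^2$, with $\dim E^1=1$, such that $\|d\Phi^t|_{E^2}\|\le Ce^{-ct}\|d\Phi^t|_{E^1}\|$.

Both conditions are open. They compare expansion rates and involve neither entropy nor dimension.

**Theorem 1.** *Assume (B) or (D). There is $\gamma>0$ such that, for every compactly supported smooth $\chi$, there are $C,\lambda_0$ with*

$$\|\chi R(\lambda)\chi\|\le|\lambda|^{C}\qquad(\operatorname{Re}\lambda\ge\lambda_0,\ |\operatorname{Im}\lambda|\le\gamma),\tag{1.1}$$

$$\|\chi R(\lambda)\chi\|\le C\,\frac{\log\lambda}{\lambda}\qquad(\lambda\ge\lambda_0).\tag{1.2}$$

*In particular, the strip $|\operatorname{Im}\lambda|\le\gamma$ contains no resonances of large real part.*

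The logarithm is optimal in general: in smooth Euclidean scattering any trapping forces it [BBR].

**Corollary 2.** *In case (O), let $d+1$ be odd and assume (B) or (D). Solutions of the Dirichlet wave equation, with energy $E[u]$, satisfy*

$$\int_{\mathbb R}\!\int_\Omega\chi^2\big(|\partial u|^2+|u|^2\big)\,dx\,dt\le C\,E\big[\log^{1/2}(2+\sqrt P)\,u\big](0).$$

*For every $s>0$, and for data supported in a fixed ball,*

$$\|\chi\,\partial u(t)\|^2\le C_se^{-c_st}\,E\big[(1+P)^{s/2}u\big](0),\qquad t\ge0.$$

Section 6 shows that Theorem 1 covers:

- every strictly quarter-pinched, negatively curved manifold of type (H) with free fundamental group;
- in every dimension, a nonempty open set of obstacle configurations for which the pressure condition fails.

For $d=1$ condition (B) is automatic, so we also obtain a short proof of the gaps in [Va1, Ta]. The full conjecture remains open. In particular, I do not treat obstacle configurations that satisfy neither (B) nor (D).

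### Method

Non-conformal dynamics produces Cantor sets with arbitrarily eccentric pieces, and these need not be porous on lines. Section 2 proves an uncertainty principle in which each piece is normalized by its own affine map. Section 3 verifies its hypotheses for slices of the trapped set. Section 4 reduces the quantum problem to those slices, using phase-space balls of radius slightly or moderately larger than $h^{1/2}$.

Several ideas are borrowed. The overall strategy is from [DZa], and induction on scales is from [BD]. Logarithmic integrals are a classical tool for uniqueness theorems [HJ]. Long-time Lagrangian states appear in [NZ], and straightening at an intermediate scale appears in [DJN, Va1]. The use of a single fast direction is from [DJ, ADM].

## 2. An uncertainty principle

Balls are open, $\langle x\rangle=(1+|x|^2)^{1/2}$, and the Fourier transform is unitary. Call $Y\subset\mathbb R^d$ *$(\nu,T)$-porous* if every ball of radius $t\in[1,T]$ contains a point at distance at least $\nu t$ from $Y$.

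**Lemma 3.** *Given $d$, $\nu\in(0,1)$ and $\ell,\varepsilon>0$, there are $T,C$ with the following property. Let $V\subset U\subset B(0,1)$ be open, with $V+B(0,\nu)\subset U$. If $f\in L^2$ and $\hat f$ is supported in a $(\nu,T)$-porous set $Y$, then*

$$\int_V|f|^2\le C\int_{U\setminus V}|f|^2+\varepsilon\int_{\mathbb R^d}|f|^2\langle x\rangle^{-\ell}.$$

*Proof.* Call the two integrals on the right $a$ and $b$. Put $g=1_Vf$ and $D(\xi)=\operatorname{dist}(\xi,Y)$. We may assume $g\ne0$. All constants below are independent of $T$.

*Step 1: $\hat g$ is exponentially small in the holes of $Y$.* For large $t$, let $m=\lfloor t/(2\sqrt d)\rfloor$, and let $k_t$ be the probability density proportional to $\prod_i(\sin x_i/x_i)^{2m}$. Its Fourier transform is supported in $\{|\xi|\le t\}$.

The normalizing integral is at least $cm^{-d/2}$. For $|x|\ge\nu/2$ we have $\prod_i|\sin x_i/x_i|\le\min(1-c,C/|x|)$. Hence

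$$k_t(x)\le Ce^{-c_0t}\langle x\rangle^{-\ell-d}\qquad(|x|\ge\nu/2).$$

The function $\phi_t=k_t*1_{V+B(0,\nu/2)}$ takes values in $[0,1]$. It satisfies $1-\phi_t\le Ce^{-c_0t}$ on $V$, and $\phi_t\le Ce^{-c_0t}\langle x\rangle^{-\ell}$ outside $U$. Since $\widehat{\phi_tf}$ vanishes where $D>t$,

$$\int_{D>t}|\hat g|^2\le\|g-\phi_tf\|^2\le a+Ce^{-2c_0t}b.$$

The resulting bound holds for all $t\ge0$, because $\|g\|^2\le Cb$. Set $\omega=c_0\min(D,T)$. Integrating against $c_0e^{c_0t}\,dt$ over $[0,T]$ gives

$$\int|\hat g|^2e^{\omega}\le e^{c_0T}a+Cb.\tag{2.1}$$

*Step 2: a mean value inequality.* The function $\hat g$ is entire, and $|\hat g(\zeta)|\le C\|g\|e^{|\operatorname{Im}\zeta|}$. For real $\xi,v$, the function $s\mapsto e^{is|v|}\hat g(\xi+sv)$ is therefore bounded in the upper half-plane. Poisson's inequality gives

$$\log|\hat g(\xi+iv)|\le|v|+\int_{\mathbb R}\log|\hat g(\xi+sv)|\,\frac{ds}{\pi(1+s^2)}.$$

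Also, $\log|\hat g|$ is subharmonic on $\mathbb R^{2d}$. So $\log|\hat g(\xi)|$ is at most the mean of $\log|\hat g(\xi+w+iv)|$ over independent standard Gaussian vectors $w,v$. Combining the two inequalities,

$$\log|\hat g(\xi)|^2\le C+\int\log|\hat g(\xi+\eta)|^2\,\Pi(\eta)\,d\eta.\tag{2.2}$$

Here $\Pi$ is the probability density of $w+sv$:

$$\Pi(\eta)=\int_{\mathbb R}\frac{e^{-|\eta|^2/(2(1+s^2))}}{(2\pi(1+s^2))^{d/2}}\,\frac{ds}{\pi(1+s^2)}\ \ge\ c\langle\eta\rangle^{-d-1}.$$

Fubini's theorem applies because $\log|\hat g|$ is bounded above on $\mathbb R^d$.

*Step 3: summing over scales.* Porosity gives $\int_{|\eta|<2t}\omega(\xi+\eta)\,d\eta\ge ct^{d+1}$ for all $\xi$ and all $t\in[1,T]$. Integrating against $t^{-d-2}dt$ yields

$$\int\omega(\xi+\eta)\,\Pi(\eta)\,d\eta\ge c\log T.$$

Add and subtract $\omega$ in (2.2) and use Jensen's inequality:

$$|\hat g(\xi)|^2\le CT^{-c}\int\big(|\hat g|^2e^\omega\big)(\xi+\eta)\,\Pi(\eta)\,d\eta.$$

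Integration in $\xi$, together with (2.1), gives $\|g\|^2\le CT^{-c}(e^{c_0T}a+Cb)$. Now take $T$ large. ∎

**Proposition 4.** *Given $d,\nu,\ell,C_1$, there are $T,\beta>0$ with the following property. Let $U_0\supset\dots\supset U_J$ be open subsets of $\mathbb R^d$, and put $U_j=\mathbb R^d$ for $j<0$. Suppose that for $0\le j<J$, the set $U_j$ is a finite disjoint union of open cells $Q$, with invertible affine maps $\Theta_Qy=L_Q(y-x_Q)$ satisfying:*

*(a) $\Theta_Q(Q\cap U_{j+1})+B(0,\nu)\subset\Theta_QQ\subset B(0,1)$;*

*(b) for every $y$, the sum over cells of level $j$ satisfies $\sum_Q\langle\Theta_Qy\rangle^{-\ell}\le C_12^{-k}$, where $k\ge0$ is least with $y\in U_{j-k}$;*

*(c) $L_Q^{-\top}Y$ is $(\nu,T)$-porous.*

*Then $\|f\|_{L^2(U_J)}\le e^{-\beta J}\|f\|$ whenever $\operatorname{supp}\hat f\subset Y$.*

*Proof.* Let $\|f\|=1$ and $a_j=\|f\|^2_{L^2(U_j)}$. Apply Lemma 3 to each $f\circ\Theta_Q^{-1}$, with $\varepsilon=1/(6C_1)$, and sum over the cells of level $j$:

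$$a_{j+1}\le C(a_j-a_{j+1})+\tfrac16\sum_{k\ge0}2^{-k}a_{j-k}.$$

Put $\mu=\max\big(\frac34,\frac{C+1/2}{C+1}\big)<1$. We have $a_i\le\mu^i$ for $i\le0$. If this holds for $i\le j$, the last sum is at most $3\mu^j$. Hence $(C+1)a_{j+1}\le(C+\frac12)\mu^j$, and $a_{j+1}\le\mu^{j+1}$. ∎

The constants do not depend on the eccentricities of the $L_Q$.

## 3. Geometry of the trapped set

In Sections 3 and 4, $F$ is a smooth symplectic embedding of an open subset of $\mathbb R^{2d}$. The set $K=F(K)$ is compact, hyperbolic, locally maximal and totally disconnected. We assume (B) or (D) for the iterates of $F$.

We use the following standard facts [KH, HPS].

- Local stable and unstable manifolds are Lagrangian, with uniform $C^\infty$ bounds.
- $K$ has local product structure and the shadowing property.
- The bundles $E^u,E^s$, and in case (D) also $E^1,E^2$, are Hölder continuous.

In case (D), let $\alpha\in(0,1]$ be a common Hölder exponent. In case (B), put $\alpha=1$. Constants are uniform over $K$, and $\asymp$ denotes comparability.

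Total disconnectedness gives the following fact.

**(∗)** *For each $\delta>0$ there is $\delta'>0$ such that every path of diameter at least $\delta$ contains a point at distance at least $\delta'$ from $K$.*

To see this, split $K$ into finitely many disjoint compact sets of diameter less than $\delta/2$. Take $\delta'$ smaller than $\delta/4$ and smaller than half their mutual distances.

### Charts

Choose an adapted inner product on $E^u$, with $E^1\perp E^2$ in case (D). For $z\in K$, take an orthonormal basis of $E^u(z)$, with first vector in $E^1$ in case (D). Take the symplectically dual basis of $E^s(z)$. These bases define affine symplectic charts $\iota_z(x,\xi)$ centered at $z$, uniformly bounded together with their inverses.

In these charts $dF(z)=\operatorname{diag}(A_z,A_z^{-\top})$. Write $A^n_z=A_{F^{n-1}z}\cdots A_z$. Fix $\theta<1<\Lambda$ such that $\|A_z^{-1}\|\le\theta^2$, $\|A_z\|\le\Lambda$, and (B) or (D) holds with the factor $C\theta^n$.

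The local unstable manifold $W^u(z)$ is parametrized by

$$p_z(x)=\iota_z(x,\nabla\varphi_z(x)),\qquad|x|<\varepsilon_0.$$

The $\varphi_z$ are bounded in $C_c^\infty$, and $\nabla\varphi_z=O(|x|^2)$. Put $X_z=p_z^{-1}(K)$. In the same way, parametrize $W^s(z)$ by $\xi$, and let $Y_z$ be the set of parameters of points of $K$.

The unstable cocycle of $F^{-1}$ consists of the transposed matrices, so it satisfies the same hypothesis. Every statement below therefore has a counterpart with $F,x,X_z$ replaced by $F^{-1},\xi,Y_z$.

Fix $z$. For small $x\in X_z$ and small $y$, put $z'=p_z(x)$ and

$$\operatorname{dist}_n(x,y)=\max_{0\le j\le n}|F^jp_z(x)-F^jp_z(y)|.$$

As long as this quantity is small, $F^jp_z(y)=p_{F^jz'}(w_j)$ for $j\le n$, where

$$w_0=S_x(y-x)+O(|y-x|^2),\qquad w_{j+1}=A_{F^jz'}w_j+O(|w_j|^2).\tag{3.1}$$

The matrices $S_x^{\pm1}$ are bounded, and $|w_j|\le\theta|w_{j+1}|$. In particular,

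$$\operatorname{dist}_n(x,y)\asymp|w_n|\asymp|F^np_z(y)-F^nz'|.$$

Set $L_n(x)=A^n_{z'}S_x$. Then $|L_n(x)v|\le\theta|L_{n+1}(x)v|$ for all $v$.

### The bunched case

**Lemma 5.** *Assume (B). There is $\varepsilon_1>0$ such that the following holds for $x\in X_z$, $|x|,|y|\le\varepsilon_1$ and $n\ge0$. If either $\operatorname{dist}_n(x,y)$ or $|L_n(x)(y-x)|$ is at most $\varepsilon_1$, the two are comparable. If in addition $y\in X_z$, then $|L_n(y)v|\asymp|L_n(x)v|$ for all $v$.*

*Proof.* Write $A^{j,n}=A^{n-j}_{F^jz'}$. Suppose first that $\operatorname{dist}_n(x,y)\le\varepsilon_2$, a small constant. By (B),

$$\|A^{l,n}\|\,|w_l|^2\le C\theta^{n-l}|A^{l,n}w_l|^2.$$

Using (3.1) and $|w_{l-1}|\le|w_l|$, we obtain

$$|w_n-A^{j,n}w_j|\le C\sum_{l=j+1}^n\theta^{n-l}|A^{l,n}w_l|^2.$$

Descending induction on $j$ gives $|w_n-A^{j,n}w_j|\le C|w_n|^2$. Also,

$$|A^{0,n}w_0-L_n(x)(y-x)|\le C\|A^{0,n}\||w_0|^2\le C|w_n|^2.$$

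Thus $|L_n(x)(y-x)|\asymp|w_n|$.

Suppose next that $|L_n(x)(y-x)|\le\varepsilon_1\ll\varepsilon_2$. The same bound holds for all $L_j$ with $j\le n$. If $j<n$ and $\operatorname{dist}_j\le C\varepsilon_1$, then $\operatorname{dist}_{j+1}\le\varepsilon_2$, and the first part improves this to $C\varepsilon_1$. By induction, the first part applies at time $n$.

For the last assertion, decrease $\varepsilon_1$ so that the comparison holds up to a large multiple of it. If $|L_n(x)v|=\varepsilon_1$, then $\operatorname{dist}_n(y,x\pm v)\le C\varepsilon_1$. Hence $|L_n(y)(x\pm v-y)|\le C\varepsilon_1$. Subtracting gives $|L_n(y)v|\le C\varepsilon_1$. The reverse inequality follows by symmetry. ∎

The next lemma says that $X_z$ is porous with respect to every small ellipsoid.

**Lemma 6.** *Assume (B), and let $X=X_z\cap B(0,\varepsilon_1/2)$. There are $\nu,c>0$ such that, for $x\in X$ and any invertible $G$ with $\|G\|\le c$, some $y\in x+GB(0,1)$ satisfies $(y+GB(0,\nu))\cap X=\emptyset$.*

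*Proof.* Let $n$ be largest with $\|L_n(x)G\|\le\varepsilon_1/2$. Choose $|v|<1$ with $|L_n(x)Gv|\asymp\varepsilon_1$. By Lemma 5, the path $F^np_z(x+tGv)$, $0\le t\le1$, has diameter at least a fixed multiple of $\varepsilon_1$. By (∗), some $y$ on this segment satisfies $\operatorname{dist}(F^np_z(y),K)\ge\delta'$.

Suppose $x'\in X\cap(y+GB(0,\nu))$. Then $|L_n(x)(x'-x)|\le\varepsilon_1$, so $L_n(x')$ and $L_n(x)$ define comparable norms. Lemma 5 gives $\delta'\le\operatorname{dist}_n(x',y)\le C\nu$. This is false for small $\nu$. ∎

### The dominated case

Let $\pi_1$ be the projection to the first coordinate, and $e_1$ the first basis vector.

**Lemma 7.** *Assume (D). There are $\nu>0$ and $\alpha'\in(0,\alpha]$ such that the following holds for small $r$ and $X=X_z\cap B(0,r)$. If $x\in X$ and $r^{1+\alpha'}\le s\le r$, then $[x_1,x_1+s]$ contains a point at distance at least $\nu s$ from $\pi_1X$.*

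*Proof.* Let $x\in X$ and $|y|\le2r$. Let $a_n=a_n(x)$ be the first diagonal entry of $A^n_{z'}$, and put $u=\pi_1w_0$. By Hölder continuity, $S_x$ is block diagonal up to $O(r^\alpha)$. Hence

$$u=c_x(y_1-x_1)+O(r^{1+\alpha}),\qquad|c_x|\asymp1.$$

Suppose $\operatorname{dist}_n(x,y)\le\varepsilon_2$, a small constant, and put $\tilde w_j=w_j/a_j$. By (3.1), (D), and $|w_l|\le C\varepsilon_2\theta^{n-l}$,

$$|\tilde w_j-ue_1|\le C\theta^jr+C\varepsilon_2\sum_{l<j}\theta^{j-l}|\tilde w_l|\qquad(j\le n).$$

Induction on $j$ gives $|\tilde w_j-ue_1|\le\frac12|u|+2C\theta^{j/2}r$. With $\eta_n=r^{1+\alpha}+\theta^{n/2}r$, it follows that

$$|a_n|\big(c|y_1-x_1|-C\eta_n\big)\le\operatorname{dist}_n(x,y)\le C|a_n|\big(|y_1-x_1|+\eta_n\big).\tag{3.2}$$

The right side increases with $n$. The induction used in Lemma 5 therefore shows that (3.2) holds whenever $|a_n|(|y_1-x_1|+\eta_n)\le\varepsilon_1$, for a small constant $\varepsilon_1$.

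Now let $n$ be largest with $|a_n(x)|s\le\varepsilon_1/3$. Then $n\ge c\log(1/r)$. For a suitable $\alpha'$ we thus have $\eta_n\le r^{1+2\alpha'}\le r^{\alpha'}s$. By (3.2) and (∗), some $y=x+te_1$ with $0\le t\le s$ satisfies $\operatorname{dist}(F^np_z(y),K)\ge\delta'$.

Suppose $x'\in X$ and $|x'_1-y_1|<\nu s$. By (3.2), the orbits of $p_z(x)$ and $p_z(x')$ are $C\theta^{n-j}$-close at each time $j\le n$. The function $\log\|dF|_{E^1}\|$, computed in the Euclidean norm, is Hölder. Hence $|a_n(x')|\asymp|a_n(x)|$. Applying (3.2) at $x'$ gives

$$\delta'\le\operatorname{dist}_n(x',y)\le C(\nu+r^{\alpha'}).$$

This is false for small $\nu$ and $r$. ∎

### Flatness

Fix a small $\varepsilon_*>0$, and put $W^{u}_*(z)=W^u(z)\cap B(z,\varepsilon_*)$. Define $W^s_*(z)$ in the same way.

**Lemma 8.** *Let $r$ be small and $z,z_1,z_2\in K$.*

*(i) If a ball of radius $r$ meets both $W^u_*(z_1)$ and $W^s_*(z_2)$, its center is within $Cr$ of $K$.*

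*(ii) Suppose $W^u_*(z_1)$ meets $B(z,r)$. Then $\iota_z^{-1}W^u_*(z_1)$ lies in a graph $\xi=\nabla\varphi(x)$, with $\varphi$ in a bounded subset of $C_c^\infty$. For some $\eta\in Y_z\cap B(0,Cr)$,*

$$|\nabla\varphi(x)-\eta|\le Cr^{1+\alpha},\qquad|\nabla^2\varphi(x)|\le Cr^\alpha\qquad(|x|\le r).$$

*Proof.* Part (i) follows from local product structure and uniform transversality.

In (ii), the graph description follows from continuity of $E^u$, since $\varepsilon_*$ is small. The leaf $W^u(z_1)$ meets $W^s(z)$ at a point $z'\in K$ whose parameter $\eta$ is $O(r)$. By Taylor's formula, it suffices to show that the slope of $E^u(z')$ in the chart $\iota_z$ is $O(|\eta|^\alpha)$. In case (D) this is Hölder continuity.

In case (B), assume $\eta\neq0$. Put $D_j=|F^{-j}z'-F^{-j}z|$ and $A^{(j)}=A^j_{F^{-j}z}$. Let $H_j$ be the slope of $E^u(F^{-j}z')$ in the chart at $F^{-j}z$. Let $n$ be largest with $D_0,\dots,D_n\le\varepsilon_1$, so that $D_n\asymp1$.

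The slopes $H_0,\dots,H_n$ are bounded. Invariance of $E^u$ gives

$$H_j=A^{-\top}H_{j+1}A^{-1}+O(D_j),\qquad A=A_{F^{-j-1}z}.$$

Lemma 5 for $F^{-1}$ gives $D_j\le C\|A^{(j)}\||\eta|$. Therefore, by (B),

$$\|H_0\|\le C\sum_{j\le n}\mathfrak m(A^{(j)})^{-2}D_j\le C|\eta|\sum_j\theta^j\le C|\eta|.\qquad∎$$

### The uncertainty principle for the slices

**Proposition 9.** *There are $\rho\in[\frac13,\frac12)$ and $\epsilon,\beta>0$ such that the scales*

$$r=h^\rho,\qquad\sigma=h^{1-\epsilon}/r$$

*satisfy $r^{2+\alpha}\le h$ and have the following property. For any fixed $C_2$, all small $h$ and all $z\in K$, the sets $X=X_z\cap B(0,C_2r)$ and $Y=Y_z\cap B(0,C_2r)$ obey*

$$\big\|1_{X+B(0,\sigma)}(x)\,1_{Y+B(0,\sigma)}(hD)\big\|_{L^2\to L^2}\le h^\beta.$$

*Proof in case (B).* Take $\rho=1/3$. Condition (B) and the bound $\|A_z\|\le\Lambda$ give $\|L_n(x)\|\le C\,\mathfrak m(L_n(x))^{2-\kappa}$ for some $\kappa\in(0,1)$. Choose $\epsilon>0$ with

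$$(2-\kappa)(\tfrac13+3\epsilon)<\tfrac23-2\epsilon.$$

Let $n(x)$ be the first $n$ with $\mathfrak m(L_n(x))\ge h^{-1/3-2\epsilon}$. It takes $O(\log(1/h))$ values. By the triangle inequality, we may replace $X$ by a subset on which $n(x)=n_0$ is constant.

Put $J=\lfloor\epsilon\log(1/h)/\log\Lambda\rfloor$. For $n_0\le n\le n_0+J$ we have $\mathfrak m(L_n(x))\le Ch^{-1/3-3\epsilon}$. Consequently

$$\sigma\|L_n(x)\|\le h^\epsilon,\qquad\frac{\sigma}{h\,\mathfrak m(L_n(x))}\le h^\epsilon.\tag{3.3}$$

Split $K$ into $I$ disjoint compact pieces of diameter at most $\varepsilon_1$. The *itinerary* of $x\in X$ records the pieces visited by the forward orbit of $p_z(x)$. Fix $\delta$ much smaller than $\varepsilon_1$ and than the distances between the pieces. For $0\le j\le J$ and $n=n_0+j$, put

$$U_j=\bigcup_{x\in X}\{y:|L_n(x)(y-x)|<\delta\}.$$

These sets decrease with $j$, and $X+B(0,\sigma)\subset U_J$ by (3.3).

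A cell $Q$ of level $j$ is the union of those ellipsoids whose centers share one itinerary up to time $n$. By Lemma 5, distinct cells are disjoint, and centers in the same cell define comparable norms. Choose a center $x_Q$ in each cell and put $L_Q=c_1L_n(x_Q)$. For a small constant $c_1$, we have $\Theta_QQ\subset B(0,1)$. We now check the hypotheses of Proposition 4.

(a) Let $y\in Q\cap U_{j+1}$. Then $|L_n(x)(y-x)|<\theta\delta$ for some $x\in X$. By disjointness, $x$ is a center of $Q$. Hence $y+v\in Q$ whenever $|L_n(x)v|\le(1-\theta)\delta$, which gives the required margin.

(b) Fix $y$ and $i\ge0$, and consider the cells of level $j$ with $|\Theta_Qy|<c_1\delta\theta^{-i}$. If $i\le n$, they satisfy $|L_{n-i}(x_Q)(y-x_Q)|<\delta$. By Lemma 5, $y$ then determines their itinerary up to time $n-i$. So there are at most $I^i$ such cells, and this bound is trivial for $i>n$.

There are no such cells if $i<k$, since otherwise $y\in U_{j-i}$. Choosing $\ell$ with $I\theta^\ell\le\frac12$, we obtain

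$$\sum_Q\langle\Theta_Qy\rangle^{-\ell}\le C\sum_{i\ge k}(I\theta^\ell)^i\le C2^{-k}.$$

(c) Put $Y'=h^{-1}L_Q^{-\top}Y$. Let $\zeta\in\mathbb R^d$ and $1\le t\le T$. If $B(\zeta,t/2)$ misses $Y'$, then $\zeta$ is at distance at least $t/2$ from $Y'$. Otherwise apply Lemma 6 for $F^{-1}$ with $G=\frac t2hL_Q^\top$, whose norm tends to zero by (3.3). This gives a point of $B(\zeta,t)$ at distance at least $\nu t/2$ from $Y'$.

By (3.3), thickening $Y$ by $\sigma$ thickens $Y'$ by only $O(h^\epsilon)$. So the thickened set is $(\nu/4,T)$-porous for any fixed $T$, once $h$ is small.

Proposition 4, applied to the frequency set $h^{-1}\overline{Y+B(0,\sigma)}$, now gives the bound $e^{-cJ}$. This is a positive power of $h$.

*Proof in case (D).* Take $\rho=\frac12-3\epsilon$, with $\epsilon$ so small that $r^{2+\alpha'}\le h$. Then $\sigma=h^{1/2+2\epsilon}$. It suffices to prove the estimate in one variable for $\pi_1X$ and $\pi_1Y$.

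Let $J=\lfloor\epsilon\log_2(1/h)\rfloor$, $s_j=2^{-j}h^{1/2}$, and

$$U_j=\pi_1X+(-\nu s_j,\nu s_j).$$

The cells are the connected components. By Lemma 7 they have length at most $3s_j$. Choose $x_Q\in Q\cap\pi_1X$ and $L_Q=1/(3s_j)$.

Condition (a) holds with margin $\nu/6$. The points $x_Q$ are $2\nu s_j$-separated, so

$$\sum_Q\langle\Theta_Qy\rangle^{-2}\le C\big\langle\operatorname{dist}(y,\pi_1X)/s_j\big\rangle^{-1}\le C2^{-k}.$$

This is (b). Condition (c) follows as above, now from Lemma 7 for $F^{-1}$. Indeed, the scales $th/(3s_j)$ lie between $h^{1/2}/3\gg\sigma$ and $Th^{1/2-\epsilon}\ll r$. Finally $\sigma\ll s_J$, so Proposition 4 gives the result. ∎

## 4. Open quantum maps

Let $\operatorname{Op}$ denote semiclassical Weyl quantization. By an *FIO* we mean a compactly microlocalized semiclassical Fourier integral operator of order zero associated with $F$, whose amplitudes are bounded in $C^\infty$ uniformly in $h$. Remainders with kernels that are $O(h^\infty)$ in the Schwartz space are allowed.

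We use three rules of the standard calculus [Zw1], also for matrix symbols.

- Composition with a pseudodifferential operator multiplies principal symbols.
- An FIO with zero principal symbol is $h$ times an FIO.
- The norm of an FIO is at most the supremum of the norm of its principal symbol, plus $o(1)$.

**Theorem 10.** *There are a neighborhood $\mathcal V$ of $K$ and constants $\beta,C_0>0$ with the following property. If $M$ is an FIO whose input is microlocalized in $\mathcal V$, then for small $h$,*

$$\|M^{2N}\|\le h^\beta\max(1,\|M\|)^{2N},\qquad N=\lceil C_0\log(1/h)\rceil.$$

The first step is to write $M^N$ as a sum of operators that produce Lagrangian states on true unstable leaves.

**Lemma 11.** *Fix a small $\delta_1\ll\varepsilon_*$. For suitable $\mathcal V$ and $C_0$, we have $M^N=\sum_wM_w+O(h^\infty)$, with at most $h^{-C}$ terms. For each $w$ there is $z_w\in K$ such that, uniformly in $w$:*

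*(i) the range of $M_w$ is microlocalized in $B(z_w,\delta_1)$;*

*(ii) if $q:\mathbb R^{2d}\to\mathbb R^d$ vanishes on $W^u_*(z_w)$ and has bounded derivatives of all positive orders, then*

$$\|\operatorname{Op}(q)^{\otimes k}M_w\|\le C_kh^{k-C}\qquad\text{for every }k\ge0.$$

*Here $\operatorname{Op}(q)^{\otimes k}$ is the vector of all $k$-fold products of components, and $C$ is independent of $k$.*

*Proof.* Choose finitely many cutoffs $\chi_a$, supported in very small balls centered on $K$, whose sum is $1$ on a neighborhood $\mathcal V$ of $K$. Put $M_a=M\operatorname{Op}(\chi_a)$ and $M_w=M_{w_{N-1}}\cdots M_{w_0}$. The number of words, and the norms of all products, are at most $h^{-C}$. We may therefore discard every word for which some $F(\operatorname{supp}\chi_{w_j})$ misses $\operatorname{supp}\chi_{w_{j+1}}$.

For each remaining word, shadowing gives an orbit $z_j=F^jz_0$ in $K$ with $\operatorname{supp}\chi_{w_j}\subset B(z_j,c\delta_1)$. Put $z_w=z_N$. This proves (i).

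Let $q_j=(\xi-\nabla\varphi_{z_j}(x))\circ\iota_{z_j}^{-1}$ and $\mathsf Q_j=\operatorname{Op}(q_j)$. Since $F$ preserves unstable leaves, near $z_j$ we have $q_{j+1}\circ F=H_jq_j$. The matrix function $H_j$ is uniformly smooth, and $H_j(z_j)=A_{z_j}^{-\top}$. Thus $\|H_j\|\le\theta$ on $\operatorname{supp}\chi_{w_j}$.

The calculus gives $\mathsf Q_{j+1}M_{w_j}=M'\mathsf Q_j+hM''$, where the principal symbol of $M'$ is $H_j$ times that of $M_{w_j}$. Repeating this $k$ times,

$$\mathsf Q_{j+1}^{\otimes k}M_{w_j}=\sum_{l=0}^kh^{k-l}M_{j,k,l}\,\mathsf Q_j^{\otimes l},\qquad\|M_{j,k,l}\|\le C_k.$$

The principal symbol of $M_{j,k,k}$ is $H_j^{\otimes k}$ times that of $M_{w_j}$. So for $h$ small depending on $k$, we have $\|M_{j,k,k}\|\le C_*\theta^k$, with $C_*\ge1$ independent of $k$.

The numbers $n_k(j)=C_*^{-j}\|\mathsf Q_j^{\otimes k}M_{w_{j-1}}\cdots M_{w_0}\|$ therefore satisfy $n_0(j)\le1$, $n_k(1)\le C_k$, and

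$$n_k(j+1)\le\theta^kn_k(j)+C_k\sum_{l<k}h^{k-l}n_l(j).$$

Induction on $k$, and then on $j$, gives $n_k(j)\le C_k'(\theta^{j/2}+h)^k$. Take $C_0=2/\log(1/\theta)$. Then $n_k(N-1)\le C_k''h^k$ and $C_*^N\le h^{-C}$.

In the last step, use $q$ in place of $q_N$. Since $q\circ F$ is also a smooth matrix multiple of $q_{N-1}$, the same expansion holds with bounded coefficients. This proves (ii). ∎

*Proof of Theorem 10.* Shrink $\mathcal V$ so that Lemma 11 also applies to $M^*$ and $F^{-1}$. Let $r,\sigma$ be as in Proposition 9. For unit vectors $f,g$, put $u=M^Nf$ and $v=(M^*)^Ng$.

Choose a real $b\in C_c^\infty(\mathbb R^{2d})$ with $\sum_{i\in\mathbb Z^{2d}}b(\cdot-i)^2=1$. Put $b_i=b(\cdot/r-i)$ and $\mathsf B_i=\operatorname{Op}(b_i)$. Keep only the $O(r^{-2d})$ indices with $ri$ in a large fixed ball. Rescaling phase space by $r$ gives the usual calculus with small parameter $h/r^2$. Hence $\sum\mathsf B_i^2\le2$, and

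$$\langle u,v\rangle=\sum_i\langle\mathsf B_iu,\mathsf B_iv\rangle+O(h/r^2)\|u\|\|v\|+O(h^\infty).\tag{4.1}$$

*Leaves that miss a ball.* Suppose $\operatorname{supp}b_i$ is at distance at least $r$ from $W^u_*(z_w)$. We claim that $\mathsf B_iM_w=O(h^\infty)$.

If the support misses $B(z_w,2\delta_1)$, this follows from Lemma 11(i). Otherwise $|q_N|\ge cr$ on it. Elliptic division, repeated $k$ times, gives $\mathsf B_i=\mathsf B'\mathsf Q_N^{\otimes k}+O(h^\infty)$ with $\|\mathsf B'\|\le C_kr^{-k}$. Lemma 11(ii) then bounds $\mathsf B_iM_w$ by $C_k(h/r)^kh^{-C}$, which proves the claim.

The same holds for $M^*$ and stable leaves. By Lemma 8(i), only those $i$ for which $ri$ is within $Cr$ of some $z\in K$ contribute to (4.1). Fix such $i$ and $z$. Conjugate by the unitary operator quantizing the affine map $\iota_z$, so that we work in that chart.

*Leaves that pass near the ball.* For each remaining word, take $\varphi$ and $\eta\in Y$ from Lemma 8(ii), applied with radius $Cr$. Lemma 11(ii), with $q=\xi-\nabla\varphi(x)$, shows that

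$$M_wf=e^{i\varphi/h}a,\qquad\|a\|_{H^k}\le C_kh^{-C}.$$

Since $r^{2+\alpha}\le h$ and $r^3\le h$, we have

$$|\nabla^k(\varphi(x)-x\cdot\eta)|\le C_khr^{-k}\qquad(k\ge1,\ |x|\le Cr).$$

Up to $O(h^\infty)$, we may insert to the right of $\mathsf B_i$ a smooth cutoff $\psi(x/r)$ equal to $1$ near the spatial support of its symbol. Each commutator of $\partial_x$ with $\mathsf B_i$ costs a factor $r^{-1}$. Therefore

$$\big\||hD-\eta|^k\,\mathsf B_i\psi(x/r)M_wf\big\|\le C_k(h/r)^kh^{-C}.$$

Since $h/r=h^\epsilon\sigma$, the part of $\mathsf B_iM_wf$ with frequency outside $B(\eta,\sigma)$ is $O(h^\infty)$.

Sum over the polynomially many words, and apply the same argument to $M^*$ with $x$ and $\xi$ exchanged. This gives

$$\mathsf B_iu=1_{Y+B(0,\sigma)}(hD)\,\mathsf B_iu+O(h^\infty),\qquad\mathsf B_iv=1_{X+B(0,\sigma)}(x)\,\mathsf B_iv+O(h^\infty).$$

By Proposition 9,

$$|\langle\mathsf B_iu,\mathsf B_iv\rangle|\le h^\beta\|\mathsf B_iu\|\|\mathsf B_iv\|+O(h^\infty).$$

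Cauchy–Schwarz in (4.1) now yields

$$|\langle M^{2N}f,g\rangle|\le C(h^\beta+h^{1-2\rho})\|M\|^{2N}+O(h^\infty).$$

Decreasing $\beta$ finishes the proof. ∎

## 5. Proofs of Theorem 1 and Corollary 2

Consider a sequence of $\lambda$ with $\operatorname{Re}\lambda\to\infty$ and $|\operatorname{Im}\lambda|\le1$, and put $h=1/\operatorname{Re}\lambda$. A family is *tempered* if its local norms are bounded by powers of $1/h$. We use two standard facts, valid in all dimensions.

**(P) Propagation.** *Suppose $\|\chi R(\lambda)\chi\|$ grows faster than every power of $1/h$. Then there is a tempered family $u$, satisfying the boundary condition, with $(P-\lambda^2)u=O(h^\infty)$ locally. Its semiclassical wavefront set meets $\mathcal K$ and consists of backward trapped points.*

In cases (O) and (E), take $u=R(\lambda)\chi f$ for an almost maximizing $f$, and normalize it in $L^2$ of a large compact set. Far out, $u$ is given by the free outgoing resolvent. It is therefore tempered and has no incoming wavefront set there.

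Its wavefront set is nonempty and closed. It is invariant by propagation of singularities ([MS]; see [NSZ2, §6] for obstacles). It is therefore backward trapped, and it contains backward limit points, which lie in $\mathcal K$.

In case (H), normalize $u$ in the Sobolev space of Vasy's method instead. Add an absorbing term microlocalized arbitrarily close to $\mathcal K$. The resulting operator has a polynomially bounded inverse, whose wavefront relation consists of the diagonal, the forward flow, and pairs with backward trapped output [DZw, Theorems 5.34 and 5.35]; see also [Ta, §2.2]. Applying this inverse to the equation for $u$ gives both conclusions.

**(M) Monodromy.** *There are finitely many disjoint sections of the flow, symplectically identified with disjoint open subsets of $\mathbb R^{2d}$. They meet every trapped ray and intersect $\mathcal K$ in a compact set $K$. The return map $F$ and return time $\tau$ are smooth near $K$.*

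*For $u$ as above, the microlocal Cauchy data on the sections form a tempered, compactly microlocalized family $v$. Its wavefront set lies in the trace of $\operatorname{WF}_h(u)$ on the sections, with equality near $K$. Moreover, $v=\mathcal Mv$ microlocally near $K$, where $\mathcal M$ is an FIO whose principal symbol has modulus $e^{-\tau\operatorname{Im}\lambda}$ near $K$.*

For manifolds, see [NSZ1, §§2 and 4], recalled in [Ta, §3.1]. For obstacles, see [Ge, Appendix II] and [NSZ2, §6]. There Ikawa's condition keeps $K$ away from glancing rays. The Cauchy data are normalized so that their squared norm is the flux through the section, and this gives the stated modulus.

*Proof of Theorem 1.* The pair $(F,K)$ satisfies the assumptions of Section 3. In particular, $K$ is locally maximal because an orbit that stays near it is trapped. Take $\mathcal V,\beta,C_0$ from Theorem 10, with $\mathcal V$ small. Fix $\tau_*>\sup_{\mathcal V}\tau$, and choose $\gamma\in(0,1)$ with $2C_0\tau_*\gamma<\beta$.

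If (1.1) fails, there is a sequence in the strip to which (P) and (M) apply. Choose $\chi_1\in C_c^\infty(\mathcal V;[0,1])$ equal to $1$ near $K$, and put $M=\mathcal M\operatorname{Op}(\chi_1)$. For small $h$ we have $\|M\|\le e^{\tau_*\gamma}$. Theorem 10 then gives $\|M^{2N}\|\le\frac12$.

The wavefront set of $v-Mv$ is compact, backward trapped, and disjoint from $K$. None of its points is forward trapped. By compactness, all of them leave $\operatorname{supp}\chi_1$ within a bounded number of steps. Hence $M^{j_0}(v-Mv)=O(h^\infty)$ for some fixed $j_0$.

Put $v'=M^{j_0}v$. Then $v'=Mv'+O(h^\infty)$, and so $v'=M^{2N}v'+O(h^\infty)$. It follows that $v'=O(h^\infty)$. But $v'=v$ microlocally near $K$, and $\operatorname{WF}_h(v)$ meets $K$. This contradiction proves (1.1).

For (1.2) we use the maximum principle, as in [Bu]. Self-adjointness gives $\|\chi R(\lambda)\chi\|\le C/(\operatorname{Re}\lambda\,\operatorname{Im}\lambda)$ above the real axis. For large real $\mu$, consider

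$$e^{-(\lambda-\mu)^2}\mu^{-iL(\lambda-\mu)}\chi R(\lambda)\chi$$

on the rectangle $|\operatorname{Re}\lambda-\mu|\le\mu/2$, $-\gamma\le\operatorname{Im}\lambda\le1/\log\mu$. For a large fixed $L$, its norm is $O(\log\mu/\mu)$ on all four sides. Evaluating at $\lambda=\mu$ gives (1.2). ∎

*Proof of Corollary 2.* In odd dimensions the Dirichlet resolvent has no real poles, including at zero [DZw, Chapter 4]. The spectral density of $\sqrt P$ is $e(\lambda)=\frac{\lambda}{\pi i}(R(\lambda)-R(-\lambda))$. By (1.2) and local elliptic estimates, for $\lambda>0$,

$$\|\chi e(\lambda)\chi\|\le C\lambda^2\langle\lambda\rangle^{-2}\log(2+\lambda),\qquad\|\chi\nabla e(\lambda)\nabla^*\chi\|\le C\lambda^2\log(2+\lambda).$$

Kato's smoothing inequality states that

$$\int\|Se^{\pm it\sqrt P}f\|^2dt\le2\pi\sup_\lambda\|Se(\lambda)S^*\|\,\|f\|^2.$$

Apply it with $S=S_0\log^{-1/2}(2+\sqrt P)$, where $S_0$ is $\chi$, $\chi P^{-1/2}$ or $\chi\nabla P^{-1/2}$. This gives the first estimate.

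After decreasing $\gamma$, the resolvent is holomorphic and polynomially bounded on the whole strip $|\operatorname{Im}\lambda|\le\gamma$. Shifting the contour in the Laplace representation of $u$, as in [Ik], gives the second estimate for large $s$. Interpolation with the energy estimate gives it for every $s>0$. ∎

## 6. Examples

### Pinched manifolds

Let $\Omega$ be of type (H), with free fundamental group and sectional curvatures in $[-b^2,-a^2]$, where $0<a\le b<2a$. The group is convex cocompact, so its limit set is homeomorphic to its boundary, which is totally disconnected. Thus $\mathcal K$ is of Cantor type.

Comparison of Jacobi fields gives $\mathfrak m(d\Phi^t|_{E^u})\ge ce^{at}$ and $\|d\Phi^t|_{E^u}\|\le Ce^{bt}$. This is (B). Theorem 1 therefore applies, whatever the dimension of the limit set.

### A criterion for obstacles

Suppose that $\kappa_{\max}<2\kappa_{\min}\cos^2\phi$ at every trapped reflection. Here $\phi$ is the angle of incidence, and $\kappa_{\min},\kappa_{\max}$ are the extreme principal curvatures. For round balls this says $\phi<45^\circ$. We show that (B) holds.

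The curvature matrix $U$ of a wavefront evolves by $U\mapsto U(1+tU)^{-1}$ in free flight. At a reflection it increases by a matrix with eigenvalues in $[2\kappa_{\min}\cos\phi,\,2\kappa_{\max}/\cos\phi]$. By compactness, the condition number of this increment is at most some $\mu<2$.

Both operations preserve the class of positive matrices with condition number at most $\mu$. The unstable front is a limit of initially flat fronts, so it belongs to this class. Unstable Jacobi fields satisfy $\dot J=UJ$. Hence $\|d\Phi^t|_{E^u}\|\le C\,\mathfrak m(d\Phi^t|_{E^u})^\mu$, which implies (B).

### Obstacles with positive pressure

**Proposition 12.** *For every $d\ge2$, there is a nonempty $C^\infty$-open set of configurations of type (O) in $\mathbb R^{d+1}$ that satisfy (D) and have $\mathcal P(-\frac12\log J^u)>0$.*

*Proof.* Let $c_1,\dots,c_m\in\mathbb R^2$ be the $m$-th roots of unity, and let $\varrho=9/m^2$. Consider the ellipsoids

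$$\{(x',x'')\in\mathbb R^2\times\mathbb R^{d-1}:\ |x'-c_i|^2+\delta^2|x''|^2\le\varrho^2\}.$$

The distance from one $c_i$ to the line through two others is at least $1-\cos(2\pi/m)$. This exceeds $2\varrho$ for large $m$, so Ikawa's condition holds.

Every bi-infinite itinerary without immediate repetitions is realized by exactly one trapped ray. By symmetry, that ray lies in the plane $x''=0$. The bundle $E^u$ splits into the planar unstable line and the vertical directions. As $\delta\to0$, the vertical curvatures tend to zero, and so do the vertical expansion rates, uniformly. The planar dynamics does not change. Hence (D) holds for small $\delta$, and the pressure tends to that of the planar system.

It remains to show that the planar pressure is positive for large $m$. Keep only the itineraries whose chords $c_ic_j$ make angles $\alpha_k\in[0,2\pi/5]$ with the radii at their endpoints. There are $(\frac45+o(1))m$ choices at each step.

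The $k$-th flight has length $2\cos\alpha_k+o(1)$. The preceding angle of incidence satisfies $\phi_k\le\frac12(\alpha_{k-1}+\alpha_k)+o(1)$. Using concavity of $\log\cos$, the expansion on this flight is

$$(1+o(1))\frac{4\cos\alpha_k}{\varrho\cos\phi_k}\le\frac{4+o(1)}{\varrho}\Big(\frac{\cos\alpha_k}{\cos\alpha_{k-1}}\Big)^{1/2}.$$

The last factors telescope. The pressure of the billiard map is therefore at least

$$\log\big(\tfrac45m\big)-\tfrac12\log(4/\varrho)+o(1)=\log\tfrac65+o(1)>0.$$

The pressure of the flow has the same sign. Ikawa's condition, domination and positivity of the pressure all persist under small perturbations of the obstacles. ∎
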